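\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\SL}{\mathcal{S}}
\newcommand{\En}{\mathcal{I}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Es}{\mathcal{E}}
\newcommand{\Pp}{\mathcal{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\intr}{int}

\title{Single Layer Potentials on Lipschitz Surfaces\\ of Higher Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the equation
\[
\int_S \frac{U(Q)}{|P-Q|^{N-1}}\,dS(Q)=F(P),\quad P\in S,
\]
on an $N$-dimensional surface $S$ in $\R^n$, with the logarithmic kernel if $N=1$. In codimension one, the theorems of F.~and M.~Riesz and of Dahlberg show that the equilibrium measure, which corresponds to a constant $F$, is absolutely continuous. We prove that these theorems fail in higher codimension. For every $N$, there are a bi-Lipschitz sphere in $\R^{N+2}$ and a Lipschitz graph in $\R^{2N+2}$ whose equilibrium measures are supported on sets of dimension less than $N$, and on which the equation with $F=1$ has no solution in $L^2$. In particular, Makarov's theorem fails for rectifiable Jordan curves in $\R^3$. The converse implication, from absolute continuity to rectifiability, also fails in codimension two. On graphs with a small Lipschitz constant, however, the equilibrium measure is shown to have an $L^p$-density in every codimension.
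\end{abstract}

\section{Introduction}

Let $S$ be a compact $N$-dimensional Lipschitz surface in $\R^n$, where $1\le N<n$. We consider the \emph{single layer equation}
\begin{equation}\label{eq:main}
\int_S \frac{U(Q)}{|P-Q|^{N-1}}\,dS(Q)=F(P),\quad P\in S,
\end{equation}
where the kernel is replaced by $-\log|P-Q|$ if $N=1$. To treat all $N$ together, put
\[
k(r)=\int_r^1 t^{-N}\,dt,\qquad
\SL\mu(P)=\int k(|P-Q|)\,d\mu(Q),\qquad
\En(\mu)=\int\SL\mu\,d\mu .
\]
For $N\ge2$, we have $k(r)=(r^{1-N}-1)/(N-1)$. The \emph{equilibrium measure} of a compact set is the probability measure on that set which minimizes the energy $\En$. A probability measure whose potential is constant on the set is necessarily this minimizer.

The case $n=N+1$ is well understood, since the equilibrium measure is then harmonic measure with pole at infinity. It is absolutely continuous on rectifiable curves in the plane (F.~and M.~Riesz; see~\cite{GM}), on Lipschitz surfaces (Dahlberg~\cite{dahlberg}), and on chord-arc surfaces (David and Jerison~\cite{DJ}, Semmes~\cite{semmes}). It has dimension one on every planar continuum (Makarov~\cite{makarov}). Equation~\eqref{eq:main} was solved in $L^2$ on Lipschitz surfaces by Verchota~\cite{verchota}, and in $L^p$, for $p$ close to one, on chord-arc surfaces by Mourgoglou and Tolsa~\cite{MT}. Kozlov, Thim and Turesson~\cite{KTT} obtained local $L^p$-estimates on graphs with a small Lipschitz constant by comparing the single layer potential with a Riesz potential.

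If $n\ge N+2$, the kernel is no longer harmonic, and the maximum principle is lost. The best result known to us is due to D\k{a}browski and Orponen~\cite{DO}. They proved, for $N=1$, that the equilibrium measure is absolutely continuous wherever the set is a $C^{1,\alpha}$-graph. This leaves open the cases of $C^1$-graphs, Lipschitz graphs and rectifiable curves. For a different substitute for harmonic measure, defined by degenerate elliptic operators, Dahlberg's theorem is known to extend to higher codimension; see David, Feneuil and Mayboroda~\cite{DFM} and David and Mayboroda~\cite{DM}.

We show that no such extension exists for~\eqref{eq:main}. A measure $\mu$ is called \emph{$d$-regular} if $\mu(B(P,r))$ is comparable to $r^d$ for $P\in\supp\mu$ and $0<r\le1$. It is then comparable to the Hausdorff measure $\Hm^d$ on its support. Our main result, proved in Section~\ref{s:proofmain}, is the following.

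\begin{theorem}\label{t:main}
For every $N\ge1$, there exists $d_0<N$ with the following property. If $d_0\le d<N$, there is a surface $S$ of each of the two types
\begin{enumerate}
\item[{\rm(a)}] a bi-Lipschitz image in $\R^{N+2}$ of the $N$-dimensional sphere,
\item[{\rm(b)}] the graph in $\R^{2N+2}$ of a Lipschitz map on a cube in $\R^N$,
\end{enumerate}
whose equilibrium measure $\mu$ is $d$-regular. In particular, $\mu$ is supported on a compact set of surface measure zero. The potential $\SL\mu$ is constant on all of $S$.
\end{theorem}

\noindent For $N=1$, part~(a) gives a chord-arc Jordan curve in $\R^3$ whose logarithmic equilibrium measure has dimension less than one. Thus neither the theorem of F.~and M.~Riesz nor that of Makarov holds in space. By the results quoted above, the codimension in~(a) is the smallest possible. For equation~\eqref{eq:main}, we obtain the following consequence.

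\begin{corollary}\label{c:main}
Let $S$ be one of the surfaces constructed for Theorem~\ref{t:main}, and let $F=1$. Then~\eqref{eq:main} has no non-negative solution in $L^1(S)$, and no solution in $L^p(S)$ if $p>1$ and $p\ge 2N/(N+1)$.
\end{corollary}

In codimension one, absolute continuity of harmonic measure implies rectifiability; see Azzam et al.~\cite{AHM}. In Section~\ref{s:proofconv}, we show that this half of the theory also breaks down.

\begin{theorem}\label{t:conv}
For every $N\ge1$, there is a compact, purely $N$-unrectifiable set $E\subset\R^{N+2}$ whose equilibrium measure is $N$-regular and comparable to $\Hm^N|_E$.
\end{theorem}

The Lipschitz constants in Theorem~\ref{t:main} are large. In Section~\ref{s:local}, we prove that they have to be.

\begin{theorem}\label{t:small}
Let $1<p<\infty$. There exists $\Lambda_*>0$, depending only on $n$ and $p$, such that the following holds. Suppose that a compact set $S\subset\R^n$ coincides, in an open set $\Omega$, with the graph of a map $\varphi\colon\R^N\to\R^{n-N}$ whose Lipschitz constant is at most $\Lambda_*$. Then the equilibrium measure of $S$ is absolutely continuous in $\Omega$, and its density belongs to $L^p_{\rm loc}(S\cap\Omega)$.
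\end{theorem}

\noindent In particular, on $C^1$-surfaces of any dimension and codimension, the density belongs to $L^p_{\rm loc}$ for every $p<\infty$. This contains the absolute continuity theorem of~\cite{DO}. Theorems~\ref{t:main} and~\ref{t:small} also clarify the role of a small Lipschitz constant: it is not needed for absolute continuity in codimension one, but it cannot be dispensed with in general.

For curves, Beurling's estimate limits how small $d$ can be; see Section~\ref{s:beurling}.

\begin{theorem}\label{t:beurling}
Let $N=1$, and let $S\subset\R^n$ be a continuum with more than one point. Its equilibrium measure satisfies $\mu(B(P,r))\le C(r/\diam S)^{1/2}$ for all $P$ and $r$, where $C$ is an absolute constant.
\end{theorem}

We do not know whether $\R^{2N+2}$ in Theorem~\ref{t:main}(b) can be replaced by $\R^{N+2}$. In particular, the case of Lipschitz \emph{graphs} in $\R^3$ is not settled here. Section~\ref{s:cyl} gives a local counterexample on Lipschitz graphs of codimension three for every $N$.

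To prove Theorem~\ref{t:main}, we construct the measure first and then draw the surface inside a level set of its potential. The measure lives on a Cantor set, and each piece of this set is exposed to a strong field from the other pieces. A piece is split into many smaller ones, which are spread over a thin shell perpendicular to the field. The shell has dimension $N+1$, and this is why $n\ge N+2$ is needed. The splitting makes the field stronger at every new piece, which allows the density to grow geometrically. The exact positions are found with a fixed point theorem.

Two earlier ideas enter the construction. David, Jeznach and Julia~\cite{DJJ} displaced the pieces of a planar Cantor set of small dimension so as to make a potential constant. The use of a second order term to make the gradient of a potential grow from scale to scale goes back to Wolff's snowflakes~\cite{wolff}.

\section{Properties of the Single Layer Potential}

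\subsection{Equilibrium Measures}
The kernel satisfies
\begin{equation}\label{eq:scale}
k(rt)-k(r)=r^{1-N}k(t),\qquad \nabla_Y\,k(|Y|)=-Y|Y|^{-N-1}.
\end{equation}
We use two classical facts; see Chapter~4 in~\cite{BHS}.
\begin{enumerate}
\item[(E1)] If $\nu$ is a compactly supported signed measure with total mass zero and $\En(|\nu|)<\infty$, then $\En(\nu)\ge0$, with equality only for $\nu=0$.
\item[(E2)] If $\mu$ is the equilibrium measure of $S$ and $V=\En(\mu)<\infty$, then $\SL\mu\le V$ on $\supp\mu$, and $\SL\mu\ge V$ on $S$ outside a set of capacity zero. Such a set has $\Hm^N$-measure zero.
\end{enumerate}
The potential in (E2) is bounded above on $\R^n$. Indeed, if $P'$ is a point of $\supp\mu$ nearest to $P$, then $|P'-Q|\le2|P-Q|$ for every $Q\in\supp\mu$.

\begin{lemma}\label{l:equil}
If $\mu$ is a probability measure on a compact set $S$ and $\SL\mu$ equals a finite constant $V$ on $S$, then $\mu$ is the equilibrium measure of $S$.
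\end{lemma}

\begin{proof}
If $\nu$ is a probability measure on $S$ with finite energy, then $\En(\nu-\mu)=\En(\nu)-2V+V=\En(\nu)-\En(\mu)$. Now apply (E1).
\end{proof}

\subsection{The Field of a Thin Shell}
Let $A=\{z\in\R^{N+1}:1\le|z|\le1+\delta\}$, and let $\nu_A$ be the normalized Lebesgue measure on $A$. Put
\[
a(z)=\int k(|z-z'|)\,d\nu_A(z'),\qquad
b(z)=\int\frac{a(z)-a(z')}{|z-z'|^{N+1}}\,d\nu_A(z').
\]
The function $a$ is Lipschitz and continuously differentiable, so the second integral converges absolutely. The following inequality is responsible for the growth of the field.

\begin{lemma}\label{l:shell}
There exists $\delta\in(0,1/10]$, depending only on $N$, such that
\[
|\nabla a(z)|^2+2b(z)\ge 1/8,\quad z\in A .
\]
\end{lemma}

\begin{proof}
For $1\le r\le1+\delta$, let $t=t(r)$ be the $\nu_A$-measure of the ball $\{|z'|\le r\}$. Then $t=(r-1)/\delta+O(\delta)$. Since $k$ is the Newtonian kernel of $\R^{N+1}$, the radial function $a$ satisfies $a'(r)=-tr^{-N}=-t+O(\delta)$.

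Let $|z|=r$. The Poisson kernel has integral one, so for $r'\ne r$ the mean value of $|z-z'|^{-N-1}$ over the sphere $|z'|=r'$ is $\max\{r,r'\}^{1-N}|r^2-r'^2|^{-1}$. Writing $t'=t(r')$, we obtain
\[
b(z)=\int_0^1\frac{a(r)-a(r')}{\max\{r,r'\}^{N-1}(r+r')|r-r'|}\,dt'
=\int_t^1\frac{t+t'}{4}\,dt'-\int_0^t\frac{t+t'}{4}\,dt'+O(\delta).
\]
Hence $2b=\frac14+\frac12t-\frac32t^2+O(\delta)$, and therefore
\[
|\nabla a|^2+2b=\tfrac14+\tfrac12\,t(1-t)+O(\delta). \qedhere
\]
\end{proof}

From now on, $\delta$ is fixed. We also need the unit sphere $\Sigma$ in $\R^{N+2}$, with normalized surface measure $\nu_\Sigma$. For $\zeta\in\Sigma$, the numbers
\[
c_0=\int k(|\zeta-\zeta'|)\,d\nu_\Sigma(\zeta'),\qquad
c_1=\int|\zeta-\zeta'|^{1-N}\,d\nu_\Sigma(\zeta')\ge2^{1-N}
\]
do not depend on $\zeta$. By symmetry and the identity $\zeta\cdot(\zeta-\zeta')=\frac12|\zeta-\zeta'|^2$,
\begin{equation}\label{eq:sphere}
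\int\frac{\zeta-\zeta'}{|\zeta-\zeta'|^{N+1}}\,d\nu_\Sigma(\zeta')=\frac{c_1}{2}\,\zeta .
\end{equation}

\subsection{Approximation by Point Charges}\label{s:points}
Let $M$ be a large integer and put $h=M^{-1/(N+1)}$. The shell $A$ can be partitioned into $M$ sets of equal measure, each of which has diameter at most $Ch$ and contains a relative ball of radius $ch$; see Gigante and Leopardi~\cite{GL}. Let $z_1,\dots,z_M$ be the centres of these balls. Their mutual distances are at least $ch$.

Let $z\in\R^{N+1}$, and let $z_j$ be a centre nearest to $z$. Counting the centres in dyadic annuli around $z$ gives
\begin{equation}\label{eq:sums}
\frac1M\sum_{i\ne j}|z-z_i|^{-N}\le C,\qquad
\frac1M\sum_{i\ne j}|z-z_i|^{-N-1}\le C\log M .
\end{equation}
If $|\phi(z')|\le C|z-z'|^{-N}$ and $|\nabla\phi(z')|\le C|z-z'|^{-N-1}$ near $A$, then
\begin{equation}\label{eq:riemann}
\biggl|\frac1M\sum_{i\ne j}\phi(z_i)-\int\phi\,d\nu_A\biggr|\le Ch\log M .
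\end{equation}
Indeed, the sets within distance $Ch$ of $z$ contribute $O(h)$ to both terms, and the remaining ones are handled by the mean value theorem and~\eqref{eq:sums}.

In the same way, we choose points $\zeta_1,\dots,\zeta_M\in\Sigma$ such that~\eqref{eq:sums} and~\eqref{eq:riemann} hold on $\Sigma$.

\section{Reduction to a Fixed Point Problem}

\subsection{Parameters}
Let $K$ be an integer, which will be taken large depending only on $N$. In this section and the next, $C$ and the constants in $O(\,\cdot\,)$ depend only on $N$, and $o(1)$ denotes a quantity that tends to zero as $K\to\infty$, uniformly in all other variables. Put
\[
q=K^{4(N+1)},\qquad M=q^N,\qquad h=M^{-1/(N+1)}=K^{-4N}.
\]
Choose $\lambda\in[1-K^{-3},1]$, put $\rho=\lambda/q$, and let
\[
f=0\qquad\text{or}\qquad f=(1-\lambda)\rho^2 .
\]
The mass, size and density of a piece of generation $l$ will be
\[
m_l=M^{-l},\qquad r_l=(2^{N+1}K)^{1/N}\rho^{\,l},\qquad \theta_l=m_lr_l^{-N}.
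\]
We note that
\begin{equation}\label{eq:sizes}
\theta_{l+1}=\lambda^{-N}\theta_l,\qquad 1\le r_0\le 4K,\qquad \rho\le K^{-4}h,\qquad r_1\le4K^{-3}h,
\end{equation}
and that the right-hand side of~\eqref{eq:riemann} is at most $K^{-2}$.

Pieces are indexed by finite words $v$ in the letters $1,\dots,M$, and $|v|$ denotes the length of $v$. Divide $J=[-2,2]^N$ into $M$ equal cubes with centres $\xi_j$, and put $\sigma_j(\xi)=\xi_j+\rho\xi$. For $v=j_1\dots j_l$, let $\sigma_v=\sigma_{j_1}\circ\dots\circ\sigma_{j_l}$ and $J_v=\sigma_v(J)$.

We work in $\R^{2N+2}$ and write $P=(x,y)$, with $x\in\R^N$ and $y\in\R^{N+2}$. The piece $v$ will have its centre at $P_v=(x_v,y_v)$, where $x_v=f\sigma_v(0)$. If $f=0$, the whole construction takes place in $\{0\}\times\R^{N+2}$.

\subsection{Construction of the Measure}
The unknowns are numbers $s_v$ and vectors $\epsilon_v\in\R^{N+2}$, indexed by the non-empty words, such that
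\begin{equation}\label{eq:unknowns}
|s_v|\le K^{-1},\qquad
|\epsilon_v|\le\begin{cases}K^{-1/2},&|v|=1,\\ K^{-3/2},&|v|\ge2.\end{cases}
\end{equation}
In the product topology, they form a compact convex set $\mathcal X$.

Given a point of $\mathcal X$, we define centres $y_v$, vectors $F_v\in\R^{N+2}$ and rotations $O_v\in SO(N+2)$ recursively. The vector $F_v$ will turn out to be the field that acts on the piece $v$. We write
\[
K_v=|F_v|/\theta_{|v|},\qquad \omega_v=F_v/|F_v| .
\]
For nearby unit vectors, let $R(\omega,\omega')$ be the rotation that takes $\omega$ to $\omega'$ and fixes the vectors orthogonal to both.

Fix rotations $O^0_j$ with $O_j^0e_{N+2}=-\zeta_j$. In the first generation, put
\begin{equation}\label{eq:first}
y_j=e^{s_j}\zeta_j,\qquad F_j=-\frac{c_1}{2}\zeta_j+\epsilon_j,\qquad O_j=R(-\zeta_j,\omega_j)\,O^0_j .
\end{equation}
If $|v|=l\ge1$, put
\begin{align}
y_{vj}&=y_v+r_l\,O_v\Bigl(z_j,\ \frac{s_{vj}-a(z_j)}{K_v}\Bigr),\label{eq:y}\\
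F_{vj}&=F_v+\theta_l\,O_v\Bigl[\Bigl(\nabla a(z_j),\ \frac{b(z_j)}{K_v}\Bigr)+\epsilon_{vj}\Bigr],\label{eq:F}
\end{align}
and $O_{vj}=R(\omega_v,\omega_{vj})\,O_v$. Thus $F_v=\theta_lK_vO_ve_{N+2}$. The next lemma shows that the recursion can be continued indefinitely.

\begin{lemma}\label{l:strong}
For every non-empty word $v$, we have $K_v\ge K$ and $|O_{vj}-O_v|\le C/K$.
\end{lemma}

\begin{proof}
Since $c_1\ge2^{1-N}$ and $\theta_1^{-1}=2^{N+1}K\lambda^N$, we have $K_j\ge(2-o(1))K$.

Suppose that $K_v\ge K$. By~\eqref{eq:F}, $|F_{vj}-F_v|\le C\theta_l$, which gives the estimate for the rotations. Moreover, $K_{vj}=\lambda^N|F_{vj}|/\theta_l$. If $K_v\ge2K$, it follows that $K_{vj}\ge\lambda^N(2K-C)\ge K$. If $K_v\le2K$, then~\eqref{eq:F}, \eqref{eq:unknowns} and Lemma~\ref{l:shell} give
\[
\frac{|F_{vj}|^2}{\theta_l^2}\ge K_v^2+2b(z_j)+|\nabla a(z_j)|^2-CK^{-1/2}\ge K^2+\frac1{10}.
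\]
Since $\lambda^{2N}\ge1-2NK^{-3}$, we again obtain $K_{vj}\ge K$.
\end{proof}

By~\eqref{eq:y}, $|P_{vj}-P_v|\le(1.1+o(1))r_l$. Hence the centres converge along every infinite word. Let $E$ be the set of limit points, and let $\mu$ be the image on $E$ of the uniform probability measure on infinite words. Let $E_v$ and $\mu_v$ be the parts of $E$ and $\mu$ that come from words beginning with $v$. Then $\mu_v$ has mass $m_l$, and
\begin{equation}\label{eq:ball}
E_v\subset B(P_v,1.2\,r_l),\quad |v|=l\ge1 .
\end{equation}

Let $i\ne j$ and $|P-P_{vj}|\le Cr_{l+1}$, where $l=|v|$. By~\eqref{eq:sizes}, every $Q\in E_{vi}$ satisfies
\begin{equation}\label{eq:sep}
|P-Q|\ge\begin{cases}\frac12|z_i-z_j|\,r_l,&l\ge1,\\[2pt] \frac12|\zeta_i-\zeta_j|,&l=0.\end{cases}
\end{equation}
It follows that $\mu$ is $d$-regular, with
\begin{equation}\label{eq:dim}
d=\frac{\log M}{\log(1/\rho)}=\frac{N\log q}{\log(q/\lambda)} .
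\end{equation}
As $\lambda$ varies, $d$ runs through an interval $[d_0,N]$ with $N-1<d_0<N$. In particular, $u=\SL\mu$ is continuous.

\subsection{Estimates of the Potential}
For $|v|=l\ge1$, define
\[
u_v=\SL(\mu-\mu_v),\qquad F_v^*=\nabla_yu_v(P_v),\qquad W_v=u_v(P_v)+m_lk(r_l).
\]
Let $X_v=fJ_{v'}$, where $v'$ is $v$ with its last letter removed. We begin by showing that $u_v$ is almost affine near the piece $v$.

\begin{lemma}\label{l:outer}
Let $P=(x,y)$, where $x\in X_v$ and $|y-y_v|\le4\sqrt{N+2}\,r_l$. Then
\begin{gather}
|\nabla u_v(P)|\le CK\theta_l\min\{l,(1-\lambda)^{-1}\},\label{eq:grad}\\
|\nabla_yu_v(P)-F^*_v|\le CK^{-2}\theta_l,\label{eq:affine1}\\
|u_v(P)-u_v(P_v)-F_v^*\cdot(y-y_v)|\le CK^{-2}\theta_lr_l .\label{eq:affine2}
\end{gather}
\end{lemma}

\begin{proof}
The measure $\mu-\mu_v$ is the sum of the measures $\mu_{wi}$, where $w$ is a proper initial segment of $v$ and $wi$ is not an initial segment of $v$. Consider the terms with $|w|=l'$. If $l'\ge1$, then~\eqref{eq:sep} and~\eqref{eq:sums} show that they contribute at most $C\theta_{l'}$ to $|\nabla u_v|$ and at most $C\theta_{l'}r_{l'}^{-1}\log K$ to $|\nabla^2u_v|$. If $l'=0$, the bounds are $C\le CK\theta_0$ and $C\log K\le CK^2\theta_0r_0^{-1}\log K$.

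Summing over $l'<l$, we obtain~\eqref{eq:grad} and
\[
|\nabla^2u_v(P)|\le CK^2\rho\,(\log K)\,\theta_lr_l^{-1}\le K^{-2}\theta_lr_l^{-1}.
\]
We also have $\diam X_v\le Cf\rho^{l-1}\le C(1-\lambda)\rho r_l$, so~\eqref{eq:grad} gives $|\nabla_xu_v|\diam X_v\le K^{-2}\theta_lr_l$. Taylor's formula now yields~\eqref{eq:affine1} and~\eqref{eq:affine2}.
\end{proof}

\begin{lemma}\label{l:step}
If $|v|=l\ge1$, then
\begin{gather*}
\Bigl|F^*_{vj}-F^*_v-\theta_lO_v\Bigl(\nabla a(z_j),\frac{b(z_j)}{K_v}\Bigr)\Bigr|\le CK^{-2}(\log K)\,\theta_l,\\
\bigl|W_{vj}-W_v-F_v^*\cdot(y_{vj}-y_v)-\theta_lr_l\,a(z_j)\bigr|\le CK^{-2}\theta_lr_l .
\end{gather*}
\end{lemma}

\begin{proof}
We have $u_{vj}=u_v+\sum_{i\ne j}\SL\mu_{vi}$, and the first term is controlled by Lemma~\ref{l:outer}. Let $Q\in E_{vi}$, where $i\ne j$, and put $D_i=|z_j-z_i|$. Let $Y$ be the vector $(P_{vj}-Q)/r_l$, with its $y$-part expressed in the frame $O_v$. By~\eqref{eq:y} and~\eqref{eq:ball},
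\[
Y=Y_i+O(K^{-2}),\qquad\text{where}\quad Y_i=\Bigl(0,\ z_j-z_i,\ \frac{a(z_i)-a(z_j)}{K_v}\Bigr).
\]
The middle component of $Y-Y_i$ is $O(\rho)$. Therefore the segment from $Y$ to $Y_i$ stays at distance at least $D_i/2$ from the origin. Since $a$ is Lipschitz, $|Y_i|=D_i(1+O(K^{-2}))$. The mean value theorem gives
\[
k(|Y|)=k(D_i)+O(K^{-2}D_i^{-N}),\qquad
\frac{Y}{|Y|^{N+1}}=\frac{Y_i}{D_i^{N+1}}+O(K^{-2}D_i^{-N-1}).
\]
We integrate with respect to $\mu_{vi}$, sum over $i$, and use~\eqref{eq:scale}, \eqref{eq:sums} and~\eqref{eq:riemann}. The result is
\begin{gather*}
\sum_{i\ne j}\nabla_y\SL\mu_{vi}(P_{vj})=\theta_lO_v\Bigl(\nabla a(z_j),\frac{b(z_j)}{K_v}\Bigr)+O(\theta_lK^{-2}\log K),\\
\sum_{i\ne j}\SL\mu_{vi}(P_{vj})=(m_l-m_{l+1})k(r_l)+\theta_lr_l\bigl(a(z_j)+O(K^{-2})\bigr).
\end{gather*}
Finally,
\[
m_{l+1}\bigl(k(r_{l+1})-k(r_l)\bigr)=\theta_lr_l\,k(\rho)/M=O(K^{-2}\theta_lr_l),
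\]
and both estimates follow.
\end{proof}

The first generation is treated separately. Put
\[
V=c_0-\frac{2^{-N}}{M}\sum_{i=1}^Ms_i .
\]

\begin{lemma}\label{l:top}
Let $P=(x,e^s\zeta)$, where $x\in fJ$, $|s|\le2/K$ and $\zeta\in\Sigma$. If $\zeta_j$ is a centre nearest to $\zeta$, then
\[
\Bigl|\nabla_yu_j(P)+\frac{c_1}{2}\zeta\Bigr|\le\frac{C\log K}{K},\qquad
\Bigl|u_j(P)-V+\frac{c_1}{2}s\Bigr|\le\frac{c_1-2^{-N}}{2K}.
\]
\end{lemma}

\begin{proof}
Let $Q\in E_i$, where $i\ne j$, and put $D_i=|\zeta-\zeta_i|$. We have
\begin{equation}\label{eq:radial}
|e^s\zeta-e^{s_i}\zeta_i|^2=e^{s+s_i}D_i^2+(e^s-e^{s_i})^2 ,
\end{equation}
and $P-Q$ differs from $(0,e^s\zeta-e^{s_i}\zeta_i)$ by $O(r_1)$. Letting $s$, $s_i$ and this difference decrease linearly to zero, we obtain a path of length $O(1/K)$ from $P-Q$ to $(0,\zeta-\zeta_i)$. The path stays at distance at least $D_i/2$ from the origin. The first estimate therefore follows from the mean value theorem and~\eqref{eq:sphere}--\eqref{eq:riemann}.

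By~\eqref{eq:radial}, $|P-Q|=e^{(s+s_i)/2}D_i+O(K^{-2}/D_i)$, so
\[
k(|P-Q|)=k(D_i)-\tfrac12(s+s_i)D_i^{1-N}+O(K^{-2}D_i^{-N-1}).
\]
Summation gives
\[
u_j(P)=V-\frac{c_1}{2}s-\frac1{2M}\sum_{i\ne j}s_i\bigl(D_i^{1-N}-2^{1-N}\bigr)+O(K^{-2}\log K).
\]
The expressions in parentheses are non-negative. Hence the third term has modulus at most $(c_1-2^{1-N}+o(1))/(2K)$, which proves the second estimate.
\end{proof}

\subsection{Existence of a Fixed Point}

\begin{lemma}\label{l:fixed}
There is a point of $\mathcal X$ for which $F_v=F^*_v$ and $W_v=V$ for every non-empty word $v$. The corresponding potential satisfies $u=V$ on $E$.
\end{lemma}

\begin{proof}
Define a map $(s,\epsilon)\mapsto(s^*,\epsilon^*)$ on $\mathcal X$ by
\[
s_j^*=s_j+\frac{2}{c_1}(W_j-V),\qquad \epsilon_j^*=F_j^*+\frac{c_1}{2}\zeta_j,
\]
and, for $|v|=l\ge1$,
\begin{align*}
s^*_{vj}&=a(z_j)-\frac{W_{vj}-W_v-F_v^*\cdot(y_{vj}-y_v)}{\theta_lr_l},\\
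\epsilon^*_{vj}&=\frac{O_v^{-1}(F^*_{vj}-F^*_v)}{\theta_l}-\Bigl(\nabla a(z_j),\frac{b(z_j)}{K_v}\Bigr).
\end{align*}
Since $m_1k(r_1)=o(1/K)$, Lemmas~\ref{l:step} and~\ref{l:top} show that this map takes $\mathcal X$ into itself.

The map is also continuous. Indeed, $P_v$, $F_v$ and $O_v$ are continuous functions of finitely many unknowns. By~\eqref{eq:ball}, each $\mu_v$ depends continuously on the unknowns in the weak topology. By~\eqref{eq:sep}, $P_v$ stays away from the support of $\mu-\mu_v$. The Schauder--Tychonoff theorem thus provides a fixed point.

At the fixed point, \eqref{eq:first} and~\eqref{eq:F} give $F_j=F^*_j$ and $F_{vj}-F_v=F^*_{vj}-F^*_v$. Hence $F_v=F_v^*$ for all $v$. By~\eqref{eq:y},
\[
F^*_v\cdot(y_{vj}-y_v)=\theta_lr_l\bigl(s_{vj}-a(z_j)\bigr),
\]
so the equation $s^*_{vj}=s_{vj}$ means that $W_{vj}=W_v$. The equation $s_j^*=s_j$ means that $W_j=V$.

Now let $P\in E_v$. Then
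\[
u(P)-W_v=\bigl(u_v(P)-u_v(P_v)\bigr)+\bigl(\SL\mu_v(P)-m_lk(r_l)\bigr).
\]
By~\eqref{eq:grad} and the $d$-regularity of $\mu$, the right-hand side is bounded by $l\,\theta_lr_l$ times a constant independent of $l$. This tends to zero as $l\to\infty$, so $u(P)=V$.
\end{proof}

\section{Proof of the Main Results}

Throughout this section, we use the fixed point from Lemma~\ref{l:fixed}.

\subsection{The Level Surface}
Let $\Q=[-2,2]^{N+1}$. Away from the pieces of the next generation, the level set $\{u=V\}$ is a nearly flat graph.

\begin{lemma}\label{l:level}
\mbox{}
\begin{enumerate}
\item[{\rm(i)}] Let $|v|=l\ge1$, $x\in X_v$ and $z\in2\Q$, where $|z-z_j|\ge\frac32\rho$ for all $j$. There is a unique $\tau=T_v(x,z)\in[-1,1]$ such that $u(x,y_v+r_lO_v(z,\tau))=V$.
\item[{\rm(ii)}] Let $x\in fJ$ and $\zeta\in\Sigma$, where $|\zeta-\zeta_j|\ge\frac32r_1$ for all $j$. There is a unique $s=T_\emptyset(x,\zeta)\in[-2/K,2/K]$ such that $u(x,e^s\zeta)=V$.
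\end{enumerate}
The functions $T_v$ are smooth. They are $o(1)$, together with their gradients in the second variable. If $f>0$, then $r_{|v|}|\nabla_xT_v|$ is bounded by a constant independent of $v$.
\end{lemma}

\begin{proof}
Let $P=(x,y_v+r_lO_v(z,\tau))$, where $|\tau|\le1$. By~\eqref{eq:ball}, the distance from $P$ to $E_{vi}$ is at least $\frac15|z-z_i|r_l$ for every $i$. Using~\eqref{eq:sums} and the inequality $M\rho^N\ge1/2$, we find that
\[
|\nabla\SL\mu_v(P)|\le C\theta_l,\qquad |\SL\mu_v(P)-m_lk(r_l)|\le C\theta_lr_l .
\]
Together with Lemmas~\ref{l:outer} and~\ref{l:fixed}, this gives
\[
u(P)-V=\theta_lr_l\bigl(K_v\tau+O(1)\bigr),\qquad
\nabla_yu(P)=\theta_lO_v\bigl(K_ve_{N+2}+O(1)\bigr).
\]
Since $K_v\ge K$, part~(i) and the bounds for $T_v$ follow from the implicit function theorem. For $\nabla_xT_v$, we also use~\eqref{eq:grad}.

In case~(ii), the point $P=(x,e^s\zeta)$ has distance at least $r_1/5$ from the nearest piece $E_j$. This piece contributes $O(1/K)$ to $\nabla u$ and $o(1/K)$ to $u$. By Lemma~\ref{l:top}, $\nabla_yu=-\frac12c_1\zeta+o(1)$, and $u-V$ has opposite signs at $s=\pm2/K$. We conclude as before.
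\end{proof}

We write
\[
G_v(x,z)=y_v+r_lO_v\bigl(z,T_v(x,z)\bigr),\qquad G_\emptyset(x,\zeta)=e^{T_\emptyset(x,\zeta)}\zeta .
\]
The corresponding projections are defined by $\Pi_v(y_v+r_lO_v(z,\tau))=z$ and $\Pi_\emptyset(y)=y/|y|$.

Next, we glue these graphs together over a model Cantor set in $\Sigma$. Put
\[
g_j(z)=z_j+\rho z,\qquad
g_j^0(z)=\Pi_\emptyset\bigl(\zeta_j+r_1O^0_j(z,0)\bigr),\quad z\in\R^{N+1},
\]
and $g_v=g^0_{j_1}\circ g_{j_2}\circ\dots\circ g_{j_l}$ for $v=j_1\dots j_l$. The boxes $g_j(2\Q)$ are disjoint and lie in the interior of $\Q$. The sets $g^0_j(2\Q)\subset\Sigma$ are also disjoint. Let
\[
D_v=\tfrac32\Q\setminus\bigcup_jg_j(\intr\Q),\qquad D_\emptyset=\Sigma\setminus\bigcup_jg^0_j(\intr\Q).
\]
When $v=\emptyset$ below, $g_j$ and $\rho$ are to be read as $g^0_j$ and $r_1$, and $g_\emptyset$ is the identity.

Let $x\in fJ_v$. Lemmas~\ref{l:strong} and~\ref{l:level}, together with~\eqref{eq:first} and~\eqref{eq:y}, show that the map
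\[
\beta_{vj}=g_j^{-1}\circ\Pi_v\circ G_{vj}(x,\,\cdot\,)
\]
differs from the identity by $o(1)$ in $C^1(2\Q\setminus\intr\Q)$. Fix $\chi\in C^\infty_c(\intr2\Q)$ with $\chi=1$ on $\frac32\Q$. Define $\phi_v$ on $D_v$ by
\[
\phi_v(g_j(z))=g_j\bigl(z+\chi(z)(\beta_{vj}(z)-z)\bigr),\quad z\in2\Q\setminus\intr\Q,
\]
and as the identity elsewhere. Then $\phi_v$ moves points by $o(1)\rho$, and its differential differs from the identity by $o(1)$. Put
\begin{equation}\label{eq:H}
H(x,g_v(z))=G_v(x,\phi_v(z)),\quad z\in D_v .
\end{equation}

The formulas for $v$ and $vj$ overlap on $g_{vj}(\frac32\Q\setminus\intr\Q)$. They agree there, since $G_v\circ\Pi_v\circ G_{vj}=G_{vj}$ by the uniqueness in Lemma~\ref{l:level}. The points of $\Sigma$ not covered by~\eqref{eq:H} are the intersections of the nested boxes $g_v(\Q)$. At such a point, we let $H$ be the limit of the corresponding centres $y_v$. In all cases,
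\begin{equation}\label{eq:Hball}
|H(x,g_v(z))-y_v|\le Cr_{|v|},\quad z\in\tfrac32\Q .
\end{equation}

\begin{lemma}\label{l:H}
If $f=0$, then $H(0,\,\cdot\,)$ is a bi-Lipschitz map of $\Sigma$ into the level set $\{u=V\}$.
\end{lemma}

\begin{proof}
Only the bi-Lipschitz property remains to be checked, and its constants may depend on $K$. Given two distinct points of $\Sigma$, let $v$ be the longest word such that both lie in $g_v(\frac32\Q)$, or $v=\emptyset$ if there is none. Write the points as $g_v(z)$ and $g_v(z')$.

The map $\Pi_v\circ H\circ g_v$ moves every point by $o(1)\rho$. On $D_v$, this holds because the map equals $\phi_v$. On $g_j(\Q)$, it follows from~\eqref{eq:H} and~\eqref{eq:Hball} for the words $vj$ and $vji$, and from the fact that $\beta_{vj}$ and the change of frame are close to the identity. Together with~\eqref{eq:Hball}, this gives both bounds if $|z-z'|\ge\rho/2$.

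If $|z-z'|<\rho/2$, the segment from $z$ to $z'$ (the geodesic, if $v=\emptyset$) misses every box $g_j(\Q)$, since otherwise both points would lie in $g_j(\frac32\Q)$. Along this segment, $\phi_v$ is $C^1$-close to the identity and $T_v$ has small gradient. Both bounds follow.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{s:proofmain}
Choose $\lambda<1$ so that~\eqref{eq:dim} has the prescribed value. We first show that the model Cantor set lies on an $N$-dimensional bi-Lipschitz sphere.

Extend $\sigma_j$ to $\R^{N+1}$ by $\sigma_j(z)=(\xi_j,0)+\rho z$. Since $\lambda<1$, the boxes $\sigma_j(\Q)$ are disjoint and lie in the interior of $\Q$. As $N+1\ge2$, there is a diffeomorphism $\psi$ of $\R^{N+1}$, equal to the identity outside a compact subset of $\intr\Q$, such that $\psi\circ\sigma_j=g_j$ near $\Q$ for every $j$. It is obtained by shrinking the boxes, moving them one at a time, and expanding them again; see Section~8.3 in~\cite{hirsch}. For the same reason, there is a diffeomorphism $\Psi_1\colon\R^{N+1}\cup\{\infty\}\to\Sigma$ such that $\Psi_1\circ\sigma_j=g_j^0$ near $\Q$.

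Define $\Psi_{l+1}=g_v\circ\psi\circ\sigma_v^{-1}$ on $\sigma_v(\Q)$ for $|v|=l$, and $\Psi_{l+1}=\Psi_l$ elsewhere. These maps are diffeomorphisms. Since $r_l/\rho^l$ is constant, their differentials and inverse differentials are bounded uniformly in $l$. They therefore converge uniformly to a bi-Lipschitz map $\Psi$, and $\Psi(\sigma_v(\Q))=g_v(\Q)$.

For part~(a), take $f=0$ and let $S$ be the image of the sphere $(\R^N\times\{0\})\cup\{\infty\}$ under $H(0,\Psi(\,\cdot\,))$. By Lemma~\ref{l:H}, this is a bi-Lipschitz sphere in $\R^{N+2}$.

For part~(b), take $f=(1-\lambda)\rho^2$ and put
\[
\gamma(\xi)=H\bigl(f\xi,\Psi(\xi,0)\bigr),\quad\xi\in J .
\]
This is well defined, since formula~\eqref{eq:H} for the word $v$ is used only when $\xi\in J_v$. By Lemma~\ref{l:level}, $\nabla\gamma$ is bounded outside the Cantor set $\bigcap_l\bigcup_{|v|=l}J_v$. By~\eqref{eq:Hball}, the oscillation of $\gamma$ on $J_v$ is at most $Cr_0\rho^{|v|}$.

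Given distinct $\xi,\xi'\in J$, let $v$ be the longest word such that both lie in $J_v$. If $|\xi-\xi'|$ is less than a small constant times $\rho^{|v|}$, the segment between them misses all cubes of generation $|v|+2$, and we use the gradient bound. Otherwise, we use the oscillation bound. Thus $\gamma$ is Lipschitz, and
\[
S=\{(f\xi,\gamma(\xi)):\xi\in J\}
\]
is a Lipschitz graph over the cube $fJ$.

In both cases, $E\subset S$ and $\SL\mu=V$ on $S$. By Lemma~\ref{l:equil}, the $d$-regular measure $\mu$ is the equilibrium measure of $S$. \qed

\subsection{Proof of Corollary~\ref{c:main}}
Suppose that $U$ is a solution of one of the stated kinds. Put $\nu=U\,dS$ and $m=\nu(S)$. Then $\SL\nu$ equals a constant $c$ almost everywhere on $S$. Moreover, $\En(|\nu|)<\infty$. This is clear if $U\ge0$. Otherwise, it follows from the Hardy--Littlewood--Sobolev inequality if $N\ge2$, and from H\"older's inequality if $N=1$.

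Let $\mu^l$ be the image on $S$ of the normalized Lebesgue measure on $\bigcup_{|v|=l}J_v$. These measures have bounded densities and converge weakly to $\mu$. The $\mu^l$-measure of a ball of radius $r$ is at most a constant times $r^d$, uniformly in $l$. Since $d>N-1$, it follows that $\SL\mu^l\to\SL\mu=V$ uniformly on $S$. Hence
\[
c=\int\SL\nu\,d\mu^l=\int\SL\mu^l\,d\nu\longrightarrow Vm .
\]
Consequently, $\En(\nu-m\mu)=cm-2Vm^2+Vm^2=0$, and (E1) gives $\nu=m\mu$. Since $\mu$ is singular, $U=0$, which is not a solution. \qed

\subsection{Proof of Theorem~\ref{t:conv}}\label{s:proofconv}
Take $\lambda=1$ and $f=0$. Then $E\subset\R^{N+2}$, and $\mu$ is $N$-regular by~\eqref{eq:dim}. By Lemmas~\ref{l:fixed} and~\ref{l:equil}, $\mu$ is the equilibrium measure of $E$.

By~\eqref{eq:ball} and~\eqref{eq:sep}, we have $E\cap B(P,3r_l)=E\cap B(P,6r_l)$ for all $P\in E$ and $l\ge1$. Hence $\Hm^N|_E$ has no density at any point of $E$. On a rectifiable subset, the density would exist almost everywhere; see~\cite{mattila}. Thus $E$ is purely unrectifiable. \qed

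\section{Local Estimates}\label{s:local}

Suppose first that $N\ge2$. Let $\varphi\colon\R^N\to\R^{n-N}$ have Lipschitz constant $\Lambda$, put $\Phi(x)=(x,\varphi(x))$, and define
\[
\SL_\varphi\nu(x)=\int\frac{d\nu(y)}{|\Phi(x)-\Phi(y)|^{N-1}},\quad x\in\R^N .
\]
The operator $\SL_0$ is the Riesz potential of order one. Its inverse is a constant times $\sum_iR_i\partial_i$, where $R_i$ are the Riesz transforms. As in~\cite{KTT}, we regard $\SL_\varphi$ as a perturbation of $\SL_0$, and put $T=\SL_0^{-1}(\SL_\varphi-\SL_0)$.

The kernel of $\nabla(\SL_\varphi-\SL_0)$ is $1-N$ times
\[
\frac{x-y+D\varphi(x)^{t}(\varphi(x)-\varphi(y))}{|\Phi(x)-\Phi(y)|^{N+1}}-\frac{x-y}{|x-y|^{N+1}} .
\]
We expand this in powers of $(\varphi(x)-\varphi(y))/|x-y|$. Apart from the bounded factor $D\varphi(x)$, the terms are odd kernels of Calder\'on commutators, and each term has degree at least two in $\varphi$. By Calder\'on's theorem~\cite{calderon}, polarization and the method of rotations, the terms of degree $m$ have norm at most $(C\Lambda)^m$ on $L^r$. Hence, for small $\Lambda$,
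\begin{equation}\label{eq:T}
\|T\|_{L^r\to L^r}\le C(n,r)\Lambda^2,\quad 1<r<\infty .
\end{equation}
This estimate solves the linear equation. The equilibrium measure, however, satisfies only the inequalities in (E2), so we need a result for an obstacle problem.

\begin{lemma}\label{l:obstacle}
Let $N\ge2$ and $1<p<\infty$, and let $\Lambda$ be sufficiently small, depending on $n$ and $p$. Let $\nu\ge0$ be a finite, compactly supported measure such that $\SL_\varphi\nu$ is bounded. Suppose that $g$ is Lipschitz on an open ball $B$, and that
\[
\SL_\varphi\nu\ge g\ \text{ a.e.\ in }B,\qquad \SL_\varphi\nu\le g\ \text{ on }B\cap\supp\nu .
\]
Then $\nu\in L^p_{\rm loc}(B)$.
\end{lemma}

\begin{proof}
We begin by localizing. Let $0\le\chi\in C_c^\infty(B)$, and put
\[
\sigma=\chi\nu,\qquad \psi=\chi g+\SL_\varphi(\chi\nu)-\chi\,\SL_\varphi\nu .
\]
Then $\SL_\varphi\sigma-\psi=\chi(\SL_\varphi\nu-g)$, so
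\begin{equation}\label{eq:compl}
\SL_\varphi\sigma\ge\psi\ \text{ a.e.},\qquad \SL_\varphi\sigma\le\psi\ \text{ on }\supp\sigma .
\end{equation}
The kernel $(\chi(y)-\chi(x))|\Phi(x)-\Phi(y)|^{1-N}$ is $O(|x-y|^{2-N})$, and its $x$-gradient is $O(|x-y|^{1-N})$. Since $\SL_0\nu$ is bounded, $\psi$ is Lipschitz. At infinity, $\psi=O(|x|^{1-N})$ and $\nabla\psi=O(|x|^{-N})$. Hence $\psi=\SL_0\eta$, where $\eta\in L^r$ for every $r\in(1,\infty)$.

Put $p_0=2N/(N+1)$. Let $\Es=\dot H^{-1/2}$ be the completion of $L^{p_0}$ with respect to the inner product $\langle w,w'\rangle=\int w'\,\SL_0w\,dx$. By~\eqref{eq:T}, we may assume that $T$ has norm at most $1/2$ on $L^{p_0}$ and on $L^p$. Since $T$ is symmetric with respect to this inner product, iteration of the Cauchy--Schwarz inequality gives
\[
\|Tw\|_\Es^{2^m}\le\|w\|_\Es^{2^m-1}\|T^{2^m}w\|_\Es,\quad w\in L^{p_0}.
\]
Letting $m\to\infty$, we see that $T$ has norm at most $1/2$ on $\Es$. This argument is due to Lax~\cite{lax}.

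Let $\Es_+$ be the closure in $\Es$ of the non-negative functions, and let $\Pp$ be the nearest point projection onto this cone. The measure $\sigma$ has finite energy, so its mollifications converge to $\sigma$ in $\Es$. By mollification and dominated convergence, \eqref{eq:compl} implies that
\[
\langle\sigma+T\sigma-\eta,w\rangle\ge0\ \text{ for }w\in\Es_+,\qquad
\langle\sigma+T\sigma-\eta,\sigma\rangle\le0 .
\]
This means that $\sigma=\Pp(\eta-T\sigma)$.

Next, we recall the proof of the Lewy--Stampacchia inequality~\cite{LS} in the form
\begin{equation}\label{eq:LS}
0\le\Pp w\le w^+,\quad w\in L^{p_0}.
\end{equation}
Let $\tilde w$ minimize $\|\tilde w-w\|_\Es$ subject to $0\le\tilde w\le w^+$, and put $G=\SL_0(\tilde w-w)\in\dot H^{1/2}$. Almost everywhere, $\tilde w=0$ where $G>0$, and $\tilde w=w^+$ where $G<0$. Hence $\int(\tilde w-w)G^-\,dx\ge0$. This integral is a positive multiple of
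\[
[G,G^-]=\iint\frac{(G(x)-G(y))(G^-(x)-G^-(y))}{|x-y|^{N+1}}\,dx\,dy\le-[G^-,G^-].
\]
It follows that $G\ge0$ and $\int\tilde wG\,dx=0$. Thus $\tilde w=\Pp w$, which proves~\eqref{eq:LS}.

The map $w\mapsto\Pp(\eta-Tw)$ is a contraction on $\Es$, so the iterates of $0$ converge to its fixed point $\sigma$. By~\eqref{eq:LS}, these iterates belong to $L^{p_0}\cap L^p$, and their $L^p$-norms are at most $2\|\eta\|_p$. Hence $\sigma\in L^p$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:small}}
Let $B$ be a ball such that $\Phi(\overline{2B})\subset\Omega$. Let $\nu$ be the restriction of the equilibrium measure to $\Phi(2B)$, pulled back to $\R^N$. The potential of the rest of the equilibrium measure is smooth near $\Phi(\overline B)$. If $N\ge2$, the hypotheses of Lemma~\ref{l:obstacle} therefore follow from (E2) and the remark after it.

To treat $N=1$, we add a variable. For $m\ge1$ and $t\in\R^m$ with $|t|<1$, we have
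\begin{equation}\label{eq:lift}
\int_{|t'|<1}\frac{dt'}{(D^2+|t-t'|^2)^{m/2}}=\kappa_m\log\frac1D+\Theta(D^2,t),\quad D>0,
\end{equation}
where $\kappa_m>0$ and $\Theta$ is smooth up to $D=0$. Indeed, the integral over $|t'|<R$ equals $\kappa_m\log(R/D)$ plus a constant plus a term that tends to zero as $R\to\infty$. The integral over $1<|t'|<R$, minus $\kappa_m\log R$, converges to a smooth function of $(D^2,t)$. Also, the left-hand side of~\eqref{eq:lift} is at most $C(1+\log^+(1/D))$ for all $t$.

By~\eqref{eq:lift} with $m=1$, the product of $\nu$ with Lebesgue measure on $(-1,1)$ satisfies the hypotheses of Lemma~\ref{l:obstacle} locally on the two-dimensional graph $(x,t)\mapsto(x,t,\varphi(x))$. Hence $\nu\in L^p_{\rm loc}(B)$. \qed

\subsection{The Case of Continua: Proof of Theorem~\ref{t:beurling}}\label{s:beurling}
We use radial projection, as in Beurling's theorem; see~\cite{GM}. We may assume that $\diam S=2$, and it is enough to consider $P\in\supp\mu$ and $r<1$. Since $S$ projects onto a segment of length two, $V=\En(\mu)\le\log2$. The function
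\[
w(z)=\int\log\Bigl|1-\frac{z}{|Q-P|}\Bigr|\,d\mu(Q)
=\int\log\bigl||Q-P|-z\bigr|\,d\mu(Q)+\SL\mu(P)
\]
is harmonic in the unit disc of the complex plane, slit along $[0,1)$. By (E2), it is bounded above there by $\log6$.

The continuum $S$ meets every sphere with centre $P$ and radius $t<1$. By (E2), for almost every such $t$, the sphere contains a point $P_t$ with $\SL\mu(P_t)\ge V\ge\SL\mu(P)$. Since $\bigl||Q-P|-t\bigr|\le|Q-P_t|$, it follows that $w(t)\le0$.

By monotone convergence, $w(t\pm iy)\to w(t)$ as $y\to0$. Thus $w$ is at most $\log6$ times the harmonic measure of the unit circle in the slit disc, and this is $O(|z|^{1/2})$. Finally, $\mu(B(P,r))\log2\le w(-r)\le Cr^{1/2}$. \qed

\subsection{Example: Cylinders}\label{s:cyl}
Let $\Gamma\subset\R^4$ be the Lipschitz graph given by Theorem~\ref{t:main}(b) for $N=1$, and let $\mu$ be its equilibrium measure. For $N\ge2$, the set $\Gamma\times\R^{N-1}$ is an $N$-dimensional Lipschitz graph in $\R^{N+3}$. Consider the product of $\mu$ with Lebesgue measure on the unit ball of $\R^{N-1}$.

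By~\eqref{eq:lift} with $m=N-1$, the potential of this measure is bounded, and for $|t|<1$ it agrees on the graph with a smooth function of the ambient variables. The measure is nevertheless singular. Hence Lemma~\ref{l:obstacle} is false for large $\Lambda$, for every $N\ge2$ and every $p$, as soon as the codimension is at least three.

\end{document}
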